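\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage,algorithm,algorithmic}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\st}{\textnormal{s.t.}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\var}{var}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rem}{Remark}

\begin{document}
\title{Conic Relaxations of $K$-means Clustering with Worst-Case Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prasad and Hanasusanto wrote $K$-means clustering as a generalized completely positive program. From it they derived semidefinite relaxations and a rounding algorithm, neither with a worst-case guarantee. We study the relaxation that keeps only the diagonal blocks of their program. It is at least as tight as their semidefinite relaxations, and it can be solved to any fixed relative accuracy in polynomial time. By rounding it, we obtain a randomized polynomial-time $(11/4+\eps)$-approximation algorithm for $K$-means clustering, for arbitrary $K$ and arbitrary dimension. The best previous ratio was $3+\ln 2+\eps\approx3.694$. We also prove that the semidefinite relaxations, including that of Peng and Wei, are within a constant factor of the optimum on every data set.
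\end{abstract}

\section{Introduction}

Given data points $\bm x_1,\dots,\bm x_N\in\RR^D$ and a positive integer $K\le N$, the $K$-means clustering problem asks for $K$ centers that are close to the data in the least-squares sense:
\begin{equation}\label{eq:kmeans}
Z^\star=\min\big\{\cost(\mathcal S):\ \mathcal S\subseteq\RR^D,\ 1\le|\mathcal S|\le K\big\},
\qquad
\cost(\mathcal S)=\sum_{n=1}^N\min_{\bm c\in\mathcal S}\|\bm x_n-\bm c\|^2 .
\end{equation}
The clusters are obtained by sending each point to its nearest center. Both $K$ and $D$ are part of the input.

Problem \eqref{eq:kmeans} is NP-hard to approximate within some constant factor larger than one~\cite{ACKS}. Local search achieves the ratio $9+\eps$~\cite{Kanungo}. Primal-dual methods reduced this to $6.357$~\cite{ANSW} and then to $5.92$~\cite{CEMN}. In 2026 the ratio $4+\eps$ was reached by dual fitting~\cite{CCGGLW} and by iterative rounding~\cite{Byrka}. To our knowledge the best ratio to date is $3+\ln2+\eps$, due to Anand et al.~\cite{Anand}.

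A separate line of work studies conic relaxations. The semidefinite program (SDP) of Peng and Wei~\cite{PW} is known to perform well on separated or stochastically generated data~\cite{Relax,MVW}. Prasad and Hanasusanto~\cite[Theorem 4]{PH} showed that \eqref{eq:kmeans} is equivalent to a generalized completely positive program, which is NP-hard to solve. They relaxed it to two SDPs with values $R_0^\star$ and $R_1^\star$, and proved \cite[Theorem 5]{PH} that
\begin{equation}\label{eq:PH}
Z^\star\ge R_0^\star\ge R_1^\star\ge R_2^\star,
\end{equation}
where $R_2^\star$ is the Peng--Wei bound. These results do not say how much is lost in passing from the exact program to a tractable one. Their rounding algorithm was assessed only by experiment.

Most approximation algorithms for \eqref{eq:kmeans} pass through facility location, where the limit on the number of centers is replaced by a price per center. An algorithm for that problem is \emph{Lagrangian multiplier preserving} (LMP) with ratio $\alpha$ if, relative to any fractional solution, it loses a factor $\alpha$ on the distances and nothing on the prices. For squared Euclidean distances, Byrka et al.~\cite{Byrka} obtained the LMP ratio $11/3$.

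In this paper we remove from the program of \cite{PH} the blocks that couple different clusters, and we leave the cone of each remaining block unchanged. The result is the set-partitioning relaxation used in column generation~\cite{duMerle}. We denote its value by $L^\star$. Our contributions are the following.
\begin{enumerate}
\item We give a randomized polynomial-time $(11/4+\eps)$-approximation algorithm for \eqref{eq:kmeans} (Theorem~\ref{thm:main}). Its main component is deterministic and finds $K+O_\eps(1)$ centers of cost at most $(11/4+\eps)L^\star$.
\item We improve the LMP ratio for squared Euclidean distances from $11/3$ to $11/4+\eps$ (Theorem~\ref{thm:lmp}).
\item We make \eqref{eq:PH} two-sided (Theorem~\ref{thm:chain}). On every data set,
\[
Z^\star\ge L^\star\ge R_0^\star
\qquad\text{and}\qquad
Z^\star\le 11L^\star\le\min\{22R_0^\star,\,55R_2^\star\}.
\]
We know of no earlier bound on the gaps of these SDPs by an absolute constant.
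\end{enumerate}

Section~\ref{sec:moves} proves the rounding theorem on which our results rest. Section~\ref{sec:fl} applies it to facility location. Section~\ref{sec:conic} compares the conic relaxations, and Section~\ref{sec:algo} presents the approximation algorithm.

\paragraph{Notation:} We write $[N]=\{1,\dots,N\}$ and $a_+=\max\{a,0\}$. The vector of ones is $\mathbf e$, the first basis vector is $\mathbf e_1$, and $\bm 1_{\mathcal P}$ is the indicator vector of $\mathcal P\subseteq[N]$. The matrix $\bm D$ has entries $D_{pq}=\|\bm x_p-\bm x_q\|^2$. For nonempty $\mathcal P$ we put $\bm V_{\mathcal P}=\bm 1_{\mathcal P}\bm 1_{\mathcal P}^\top/|\mathcal P|$. Then $\var(\mathcal P)=\frac12\tr(\bm D\bm V_{\mathcal P})$ is the sum of squared distances from the points of $\mathcal P$ to their centroid. A matrix is doubly non-negative if it is positive semidefinite and has non-negative entries. In statements about running time, all data are rational and $\eps$ is a fixed constant.

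\section{Rounding Moves for Fractional Clusterings}\label{sec:moves}

Fix a finite family $\mathcal F$ of candidate centers in $\RR^D$. A \emph{state} $(\mathcal O,\bm\pi)$ consists of a set $\mathcal O\subseteq\mathcal F$ of open centers and a fractional assignment $\bm\pi\in\RR_+^{\mathcal F\times[N]}$ with
\[
m_n=\sum_{\bm c\in\mathcal F}\pi_{\bm cn}\le1\qquad\forall n\in[N].
\]
The remaining mass $1-m_n$ of point $n$ is served by $\mathcal O$ at the unit cost $b_n=\dist(\bm x_n,\mathcal O)^2$. If $\mathcal O=\emptyset$, we require $m_n=1$ and set $b_n=0$. With $A_n=\sum_{\bm c}\pi_{\bm cn}\|\bm x_n-\bm c\|^2$, we define
\[
A=\sum_nA_n,\qquad
B=\sum_n(1-m_n)b_n,\qquad
\Phi_\alpha=\alpha A+B,\qquad
k=|\mathcal O|+\sum_{\bm c}\max_n\pi_{\bm cn}.
\]
The \emph{size} $k$ counts open and fractional centers. The \emph{potential} $\Phi_\alpha$ charges $\alpha$ times the true cost for the part of the solution that is still fractional. The following theorem says that one can round a state a little further without increasing either quantity on average.

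\begin{thm}\label{thm:moves}
For every state $(\mathcal O,\bm\pi)$ there are finitely many states $(\mathcal O^t,\bm\pi^t)$ and rates $\rho_t>0$ with the following properties. Each $\mathcal O^t$ arises from $\mathcal O$ by adding at most one center, and $\bm\pi^t\le\bm\pi$. If $\Delta_t$ denotes the change caused by moving to the $t$-th state, then for every $\alpha\ge11/4$,
\begin{equation}\label{eq:moves}
\sum_t\rho_t\,\Delta_tk\le0,\qquad
\sum_t\rho_t\,\Delta_t\Phi_\alpha\le-\big(\alpha-\tfrac{11}4\big)A,\qquad
\sum_t\rho_t\,(\Delta_t\Phi_\alpha)_+\le2\Phi_\alpha .
\end{equation}
\end{thm}

Our moves open each fractional center at a rate equal to its weight and delete each at unit rate. This pattern, and its analysis by a potential, come from Byrka et al.~\cite{Byrka}. There a center is deleted in favor of the nearest unit of fractional centers, and each data point is analyzed separately. Here a center is deleted in favor of centers that share points with it, as in the exponential clocks of \cite{ANS}. We then analyze all of its points together, so that cross terms in the squared distances cancel around a weighted centroid. The idea of such a cancellation is suggested by the Markov type inequality for Hilbert space~\cite{Ball}.

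For the rest of the section we fix a state and split it into \emph{pieces}. For each $\bm c$, the level sets of $(\pi_{\bm cn})_n$ express this vector as $\sum_iy_i\bm 1_{\mathcal P_i}$ with $\mathcal P_i\ne\emptyset$, $y_i>0$ and $\sum_iy_i=\max_n\pi_{\bm cn}$. Each term is a piece, with center $\bm c_i=\bm c$, member set $\mathcal P_i$ and weight $y_i$. From now on $i$ and $j$ range over the pieces of all centers. Let $\mathcal J_n=\{j:n\in\mathcal P_j\}$, so that $m_n=\sum_{j\in\mathcal J_n}y_j$.

The proof needs two lemmas. The first determines the fraction $p_{ij}$ of piece $i$ that is deleted when piece $j$ is opened. It also determines the fraction $\eta_{in}$ of the released mass of point $n$ that goes to the new center.

\begin{lem}\label{lem:balance}
For each piece $i$ there are numbers $\eta_{in}\in[0,1]$, $n\in\mathcal P_i$, not all zero, and $p_{ij}\in[0,1]$ such that, with $q_{ij}=1-p_{ij}$,
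\begin{align}
p_{ij}\sum_{n\in\mathcal P_i\setminus\mathcal P_j}\eta_{in}&=q_{ij}\,|\mathcal P_i\cap\mathcal P_j|&&\forall j,\label{eq:bal1}\\
\eta_{in}\sum_{j\notin\mathcal J_n}y_jp_{ij}&=\sum_{j\in\mathcal J_n}y_jq_{ij}&&\forall n\in\mathcal P_i.\label{eq:bal2}
\end{align}
Moreover, $\bar p_i=\sum_jy_jp_{ij}\le1$, and for all $n\in\mathcal P_i$,
\begin{equation}\label{eq:bal3}
1-m_n=1-\bar p_i+(1-\eta_{in})\sum_{j\notin\mathcal J_n}y_jp_{ij}\ \ge\ (1-\eta_{in})\sum_{j\in\mathcal J_n}y_jq_{ij}.
\end{equation}
\end{lem}

\begin{proof}
Let $\bm\eta$ range over the vectors in $[0,1]^{\mathcal P_i}$ whose largest entry is $1$. Radial projection identifies this set with the standard simplex and preserves supports. Equation \eqref{eq:bal1} defines $p_{ij}\in[0,1]$ as a continuous function of $\bm\eta$. Let $f_n(\bm\eta)$ be the right side of \eqref{eq:bal2} minus the left side. By \eqref{eq:bal1} we have $\sum_nf_n=0$. Also $f_n\ge0$ whenever $\eta_{in}=0$. Hence every $\bm\eta$ has an index $n$ in its support with $f_n(\bm\eta)\le0$. By the Knaster--Kuratowski--Mazurkiewicz lemma, the closed sets $\{f_n\le0\}$ have a common point. At this point all $f_n$ vanish, which is \eqref{eq:bal2}.

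Equation \eqref{eq:bal2} gives $\bar p_i-m_n=(1-\eta_{in})\sum_{j\notin\mathcal J_n}y_jp_{ij}$. Taking $n$ with $\eta_{in}=1$ shows that $\bar p_i\le1$. A second use of \eqref{eq:bal2} yields the inequality in \eqref{eq:bal3}.
\end{proof}

The second lemma is an inequality between quadratic forms. It is the source of the constant $11/4$.

\begin{lem}\label{lem:quad}
Let $\bm v,\bm z\in\RR^D$, $p\in(0,1]$ and $q=1-p$. Put $\tau(p)=(\frac14-p)/q$ for $p<\frac14$ and $\tau(p)=0$ otherwise, and define
\[
h(\bm x)=\|\bm x-\bm v\|^2-\tfrac{11}4\|\bm x\|^2,\qquad
\phi(\bm x)=-\|\bm x-\bm z\|^2-\tfrac38\ip{\bm x-\bm z}{\bm z}.
\]
Then there are $\bm\lambda\in\RR^D$ and $\mu\in\RR$ such that, for all $\bm x\in\RR^D$,
\begin{align}
h(\bm x)-\phi(\bm x)+\ip{\bm\lambda}{\bm x-\bm z}&\le\mu,\label{eq:F}\\
q\big(\mu+\phi(\bm x)-\tau(p)h(\bm x)\big)+p\ip{\bm\lambda}{\bm x-\bm z}
&\le\tfrac78\|\bm v\|^2+\tfrac74\big(\ip{\bm x-\bm v}{\bm z}-\tfrac14\|\bm z\|^2\big),\label{eq:G1}\\
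q\big(\mu+\phi(\bm x)-\tfrac45h(\bm x)\big)&\le\tfrac78\|\bm v\|^2+\tfrac74q\|\bm x\|^2.\label{eq:G0}
\end{align}
\end{lem}

\begin{proof}
If $p=1$, take $\bm\lambda=\frac74\bm z$. The left side of \eqref{eq:F} is a strictly concave quadratic, so a suitable $\mu$ exists. Inequality \eqref{eq:G1} reads $0\le\frac78\|\bm v-\bm z\|^2+\frac7{16}\|\bm z\|^2$, and \eqref{eq:G0} is trivial.

Now let $p<1$. Put $\bm\xi=\bm x-\bm z$, $\bm\nu=\bm v-\bm z$, $\sigma=p+q\tau(p)=\max\{p,\frac14\}$, and
\[
\kappa=q-\tfrac74(\sigma-p)>0,\qquad
\delta=q\kappa+\tfrac34p^2,\qquad
\bm w=\sigma\bm\nu+\tfrac{44\sigma-17}{16}\bm z,\qquad
\bm g=-\tfrac p\delta\bm w .
\]
Thus $\delta=\frac9{16}q+\frac34p$ for $p\le\frac14$, and $\delta=q^2+\frac34p^2$ for $p\ge\frac14$. In both cases $\delta\ge\frac37$. We choose
\[
\bm\lambda=2\bm\nu+\tfrac{41}8\bm z+\tfrac32\bm g,\qquad
\mu=\|\bm\nu\|^2-\tfrac{11}4\|\bm z\|^2+\tfrac34\|\bm g\|^2 .
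\]
Since $h(\bm x)=\|\bm\nu\|^2-\frac{11}4\|\bm z\|^2-\frac74\|\bm\xi\|^2-\ip{\bm\xi}{2\bm\nu+\frac{11}2\bm z}$, the left side of \eqref{eq:F} equals $\mu-\frac34\|\bm\xi-\bm g\|^2$. This proves \eqref{eq:F}.

\medskip\noindent\emph{Proof of \eqref{eq:G1}.} The left side minus the right side equals
\[
-\kappa\|\bm\xi\|^2+2\ip{\bm\xi}{\bm w+\tfrac34p\bm g}+\tfrac34q\|\bm g\|^2-H,
\qquad H=\big(\sigma-\tfrac18\big)\|\bm\nu\|^2+\tfrac{51-44\sigma}{16}\|\bm z\|^2 .
\]
Its maximum over $\bm\xi$ is $\frac q\delta\|\bm w\|^2-H$. By Cauchy--Schwarz, $\|\bm w\|^2\le(\Gamma_1+\Gamma_2)H$, where
\[
\Gamma_1=\frac{8\sigma^2}{8\sigma-1}=\sigma+\frac18+\frac1{8(8\sigma-1)},\qquad
\Gamma_2=\frac{(44\sigma-17)^2}{16(51-44\sigma)} .
\]
It therefore suffices to show that $\Gamma_1+\Gamma_2\le\delta/q$. Note that $\delta/q=\frac74q+\frac3{4q}-\frac32$ for $p\ge\frac14$.
\begin{itemize}
\item If $p\le\frac14$, then $\Gamma_1+\Gamma_2=\frac12+\frac9{160}<\frac9{16}\le\delta/q$.
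\item If $\frac14\le p\le\frac12$, then $\Gamma_1\le\frac23$ and $\Gamma_2\le\frac{36}{16\cdot29}<\frac1{12}$, while $\delta/q\ge\frac{\sqrt{21}-3}2>\frac34$.
\item If $p\ge\frac12$, then $\Gamma_1\le\frac76-q$ and $\Gamma_2=\frac{11}4q-\frac{61}{16}+\frac{289}{4(7+44q)}$. Hence
\[
\frac\delta q-\Gamma_1-\Gamma_2\ge\frac3{4q}+\frac{55}{48}-\frac{289}{4(7+44q)} .
\]
This is positive, because
$(7+44q)\big(\frac3{4q}+\frac{55}{48}\big)=\big(33+\frac{385}{48}\big)+\big(\frac{21}{4q}+\frac{605}{12}q\big)>41+32>\frac{289}4$.
\end{itemize}

\noindent\emph{Proof of \eqref{eq:G0}.} We have
\[
\phi(\bm x)-\tfrac45h(\bm x)-\tfrac74\|\bm x\|^2
=-\tfrac{27}{20}\|\bm x\|^2+\ip{\bm x}{\tfrac85\bm v+\tfrac{13}8\bm z}-\tfrac45\|\bm v\|^2-\tfrac58\|\bm z\|^2 .
\]
After dividing by $q$ and maximizing over $\bm x$, inequality \eqref{eq:G0} becomes
\begin{equation}\label{eq:G0red}
\tfrac34\|\bm g\|^2\le\tfrac{7p}{8q}\|\bm v\|^2+\Omega,\qquad
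\Omega=\tfrac{217}{1080}\|\bm v\|^2+\tfrac{28}{27}\ip{\bm v}{\bm z}+\tfrac{3259}{1728}\|\bm z\|^2 .
\end{equation}
The first and last coefficients of $\Omega$ exceed $\frac15$ and $\frac{15}8$. Since $(\frac{28}{27})^2$ is smaller than both $4\cdot\frac15\cdot\frac{11}8$ and $4\cdot\frac{13}{40}\cdot\frac78$, we get
\[
\Omega\ge\tfrac12\|\bm z\|^2\qquad\text{and}\qquad\Omega+\tfrac18\|\bm v\|^2\ge\|\bm z\|^2 .
\]
Write $\bm w=\sigma\bm v+\gamma\bm z$ with $\gamma=(28\sigma-17)/16$.
\begin{itemize}
\item If $p\le\frac12$, the right side of \eqref{eq:G0red} is at least $\frac{7p}{8q}\|\bm v\|^2+\frac12\|\bm z\|^2$. By Cauchy--Schwarz it suffices that
$\frac3{4\delta^2}\big(\frac87pq\sigma^2+2p^2\gamma^2\big)\le1$.
Here $pq\sigma^2\le\frac1{16}$ and $p|\gamma|\le\sigma(17-28\sigma)/16<\frac16$. So the expression is at most $\frac{49}{12}(\frac1{14}+\frac1{18})<1$.
\item If $p\ge\frac12$, the right side of \eqref{eq:G0red} is at least $\frac{3p}{4q}\|\bm v\|^2+\|\bm z\|^2$. It suffices that
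$\frac{3p^2}{4\delta^2}\big(\frac43pq+\gamma^2\big)\le1$.
The bracket is convex in $p$ and is below $\frac12$ at $p=\frac12$ and at $p=1$. Also $\delta/p=\frac74p+\frac1p-2\ge\sqrt7-2>\frac58$. So the expression is at most $\frac34\cdot\frac{64}{25}\cdot\frac12<1$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moves}]
Take $\eta_{in}$ and $p_{ij}$ from Lemma~\ref{lem:balance}. By \eqref{eq:bal1}, $p_{ij}>0$ exactly when $\mathcal P_i\cap\mathcal P_j\ne\emptyset$. For $n\in\mathcal P_i\cap\mathcal P_j$ put
\[
\tau_{ijn}=\eta_{in}\,\tau(p_{ij})+\tfrac45(1-\eta_{in})\in[0,1].
\]
There are two kinds of moves; those of rate zero are omitted.
\begin{itemize}
\item \emph{Open piece $j$, at rate $y_j$.} Add $\bm c_j$ to $\mathcal O$. A point $n\notin\mathcal P_j$ keeps the mass $y_iq_{ij}$ on each piece $i\in\mathcal J_n$. It sends a fraction $\eta_{in}$ of the released mass $y_ip_{ij}$ to the open center $\bm c_j$, and the rest to the old set $\mathcal O$. A point $n\in\mathcal P_j$ keeps the mass $y_iq_{ij}\tau_{ijn}$ on each piece $i\in\mathcal J_n$. It sends all its other mass to $\bm c_j$, including the mass that $\mathcal O$ served before.
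\item \emph{Delete piece $i$, at rate $1-\bar p_i$.} Each $n\in\mathcal P_i$ sends its mass $y_i$ to $\mathcal O$.
\end{itemize}
If $\mathcal O=\emptyset$, then \eqref{eq:bal3} shows that nothing is sent to $\mathcal O$, so the moves lead to valid states. Below we charge each mass to the center to which it is sent. This can only overestimate the new value of $B$, so it is enough to prove \eqref{eq:moves} for these charges.

\medskip\noindent\emph{Size.} Opening $j$ changes $k$ by at most $1-\sum_iy_ip_{ij}$, and deleting $i$ changes it by at most $-y_i$. The rate-weighted total is at most $\sum_jy_j-\sum_iy_i\bar p_i-\sum_iy_i(1-\bar p_i)=0$.

\medskip\noindent\emph{Potential.} First let $\alpha=\frac{11}4$. Put $h_{ijn}=\|\bm x_n-\bm c_j\|^2-\alpha\|\bm x_n-\bm c_i\|^2$. The rate-weighted change for point $n$ has three parts.
\begin{enumerate}
\item The openings of pieces $j\in\mathcal J_n$ contribute
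\[
A_n-m_n\big(\alpha A_n+(1-m_n)b_n\big)-\sum_{i,j\in\mathcal J_n}y_iy_jq_{ij}\tau_{ijn}h_{ijn}.
\]
\item The mass sent to $\bm c_j$ in the other openings contributes $\sum_{i\in\mathcal J_n}\sum_{j\notin\mathcal J_n}y_iy_jp_{ij}\eta_{in}h_{ijn}$.
\item By \eqref{eq:bal3}, the mass on each $i\in\mathcal J_n$ is sent to $\mathcal O$ at the total rate $1-m_n$. This contributes $(1-m_n)(m_nb_n-\alpha A_n)$.
\end{enumerate}
The terms containing $b_n$ cancel. Summing over $n$, the total change is
\begin{equation}\label{eq:drift}
-\tfrac74A+\sum_iy_iE_i,\qquad
E_i=\sum_jy_j\Big(p_{ij}\sum_{n\in\mathcal P_i\setminus\mathcal P_j}\eta_{in}h_{ijn}
-q_{ij}\sum_{n\in\mathcal P_i\cap\mathcal P_j}\tau_{ijn}h_{ijn}\Big).
\end{equation}

To bound $E_i$, translate the origin to $\bm c_i$ and let $\bm z=\sum_{n\in\mathcal P_i}\eta_{in}\bm x_n/\sum_{n\in\mathcal P_i}\eta_{in}$. For each $j$ with $p_{ij}>0$, apply Lemma~\ref{lem:quad} with $\bm v=\bm c_j$ and $p=p_{ij}$. Then $h(\bm x_n)=h_{ijn}$, and $\phi$ does not depend on $j$. At $\bm x=\bm x_n$, take \eqref{eq:F} with weight $p_{ij}\eta_{in}$ for $n\in\mathcal P_i\setminus\mathcal P_j$. For $n\in\mathcal P_i\cap\mathcal P_j$, take \eqref{eq:G1} with weight $\eta_{in}$ and \eqref{eq:G0} with weight $1-\eta_{in}$. Add these inequalities. The terms in $\mu$ cancel by \eqref{eq:bal1}, and those in $\bm\lambda$ cancel by the choice of $\bm z$. Now multiply by $y_j$ and sum over $j$. The terms in $\phi$ cancel by \eqref{eq:bal2}. With $\bm u_n=\sum_{j\in\mathcal J_n}y_j(\bm c_j-\bm x_n)$, what remains is
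\[
E_i\le\frac74\sum_{n\in\mathcal P_i}\Big[\frac12\sum_{j\in\mathcal J_n}y_j\|\bm c_j\|^2
+\eta_{in}\Big(-\ip{\bm u_n}{\bm z}-\frac{m_n}4\|\bm z\|^2\Big)
+(1-\eta_{in})\sum_{j\in\mathcal J_n}y_jq_{ij}\|\bm x_n\|^2\Big].
\]
The middle term is at most $\|\bm u_n\|^2/m_n$, and we bound the last term by \eqref{eq:bal3}. In the original coordinates,
\[
E_i\le\frac74\sum_{n\in\mathcal P_i}\Big[\frac12\sum_{j\in\mathcal J_n}y_j\|\bm c_j-\bm c_i\|^2
+\frac{\|\bm u_n\|^2}{m_n}+(1-m_n)\|\bm x_n-\bm c_i\|^2\Big].
\]
Since $\frac12\sum_{i,j\in\mathcal J_n}y_iy_j\|\bm c_j-\bm c_i\|^2=m_nA_n-\|\bm u_n\|^2$, it follows that $\sum_iy_iE_i\le\frac74A$. Thus \eqref{eq:drift} is non-positive.

Every mass on a piece is removed at a total rate of at least $\bar p_i+(1-\bar p_i)=1$. Hence $\sum_t\rho_t\Delta_tA\le-A$. As $\Phi_\alpha=\Phi_{11/4}+(\alpha-\frac{11}4)A$, the second inequality in \eqref{eq:moves} follows for all $\alpha\ge\frac{11}4$.

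\medskip\noindent\emph{Positive parts.} The openings of pieces in $\mathcal J_n$ have total rate $m_n\le1$, and each lowers the charge of point $n$ by at most $\alpha A_n+(1-m_n)b_n$. The other moves release each of its masses at a total rate of at most $1$, so their rate-weighted decreases sum to at most $\alpha A_n$. The weighted negative parts of the changes therefore sum to at most $2\Phi_\alpha$. The same holds for the positive parts, because the weighted total is non-positive.
\end{proof}

\section{Facility Location with Squared Distances}\label{sec:fl}

Theorem~\ref{thm:moves} will let us reach a state in which $A$ is negligible. We then need a rounding that loses nothing on $B$, while it may lose a large constant on $A$. The next lemma provides one by dependent rounding on a laminar family, in the spirit of \cite{CL,KLS}.

\begin{lem}\label{lem:coarse}
For every state there is a random nonempty set $\mathcal S\subseteq\mathcal F$ with
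\[
|\mathcal S|\le\lceil k\rceil,\qquad\mathbb E|\mathcal S|\le k,\qquad\mathbb E\cost(\mathcal S)\le576A+B .
\]
All possible outcomes can be listed in polynomial time.
\end{lem}

\begin{proof}
Give each candidate $\bm c$ the weight $\max_n\pi_{\bm cn}$. Choose $r_0>0$ such that $6r_0$ is below every positive distance between a data point and a candidate. Let $r_\ell=4^\ell r_0$ for $\ell=0,1,\dots$, until $r_\ell$ exceeds all these distances. Starting from singletons, we build successively coarser partitions of $\mathcal F$ whose blocks at level $\ell$ have diameter at most $4r_\ell$.

At level $\ell$, let $\mathcal U_n$ be the union of the current blocks that meet the closed ball of radius $r_\ell$ around $\bm x_n$. These blocks have diameter at most $r_\ell$, so $\mathcal U_n$ lies within distance $2r_\ell$ of $\bm x_n$. Scan the nonempty sets $\mathcal U_n$ by decreasing weight, and select each one that is disjoint from those already selected. Merge each selected set into a single block. Every nonempty $\mathcal U_n$ meets a selected set of at least the same weight, and that set lies within distance $6r_\ell$ of $\bm x_n$.

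Order $\mathcal F$ so that every block of every level is consecutive. Lay out the weights in this order as adjacent half-open intervals. Draw $\omega$ uniformly from $[0,1)$, let $\mathcal T$ be the set of candidates whose intervals meet $\omega+\mathbb Z$, and put $\mathcal S=\mathcal O\cup\mathcal T$. The bounds on $|\mathcal S|$ are immediate, and there are at most $|\mathcal F|+1$ outcomes. A block of weight $w$ meets $\mathcal T$ with probability $\min\{1,w\}$. In particular, $\mathcal S\neq\emptyset$.

Given $r\ge0$, use the first level with $r_\ell\ge r$, or the last level if there is none. At level $0$ the selected set lies at distance zero from $\bm x_n$, and otherwise $6r_\ell\le24r$. Hence
\[
\mathbb P\big(\dist(\bm x_n,\mathcal T)>24r\big)\le1-m_n+\sum_{\bm c:\ \|\bm x_n-\bm c\|>r}\pi_{\bm cn}.
\]
Integrate with respect to $s=576r^2$ over $[0,b_n]$, or over $[0,\infty)$ if $\mathcal O=\emptyset$. This gives $\mathbb E\dist(\bm x_n,\mathcal S)^2\le(1-m_n)b_n+576A_n$.
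\end{proof}

\begin{thm}\label{thm:lmp}
For $\alpha>11/4$ and $\lambda\ge0$, one can compute in polynomial time a nonempty set $\mathcal S\subseteq\mathcal F$ such that
\[
\cost(\mathcal S)+\lambda|\mathcal S|\le\alpha A+\lambda k\qquad\text{for every state }(\emptyset,\bm\pi).
\]
\end{thm}

\begin{proof}
For fixed $\mathcal O$, minimizing $\Phi_\alpha+\lambda k$ over $\bm\pi$ is a linear program. Start with $\mathcal O=\emptyset$, and add single centers as long as this strictly lowers the optimal value. At the final optimal state, no move of Theorem~\ref{thm:moves} lowers $\Phi_\alpha+\lambda k$. The first two inequalities in \eqref{eq:moves} then force $A=0$ in that state. We output the best outcome of Lemma~\ref{lem:coarse}.
\end{proof}

Let $L(\mathcal F)$ be the minimum of $A$ over all states $(\emptyset,\bm\pi)$ of size at most $K$. This is the standard linear programming relaxation with centers in $\mathcal F$. The two-solution rounding of Jain and Vazirani~\cite{JV} turns Theorem~\ref{thm:lmp} into a bound on its gap.

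\begin{coro}\label{cor:gap}
For every finite $\mathcal F$ we have $Z^\star\le11L(\mathcal F)$.
\end{coro}

\begin{proof}
Let $\alpha\downarrow\frac{11}4$ in Theorem~\ref{thm:lmp}. By linear programming duality, the cheapest distribution on nonempty subsets of $\mathcal F$ with mean size at most $K$ has mean cost at most $\frac{11}4L(\mathcal F)$. Take a basic optimal distribution. If it consists of one set, we are done. Otherwise it gives weights $a$ and $b=1-a$ to sets $\mathcal S_1,\mathcal S_2$ of sizes $k_1<K<k_2$, with $ak_1+bk_2=K$.

Choose $\mathcal T\subseteq\mathcal S_2$ of size $k_1$ that contains a nearest $\mathcal S_2$-center of each center in $\mathcal S_1$. Take $\mathcal S_1$ with probability $a$, and $\mathcal T$ otherwise. Independently add a uniformly random set of $K-k_1$ centers from $\mathcal S_2\setminus\mathcal T$, so that each is added with probability $b$.

Consider a point at distances $d_1,d_2$ from $\mathcal S_1,\mathcal S_2$. If its nearest $\mathcal S_2$-center is in $\mathcal T$, its expected cost is at most $ad_1^2+bd_2^2$. Otherwise it is at most $bd_2^2+a^2d_1^2+ab(2d_1+d_2)^2$. Since $\frac{4b}{4-a}+\frac a3\le1$, Cauchy--Schwarz gives $ab(2d_1+d_2)^2\le a(4-a)d_1^2+3bd_2^2$. In both cases the expected cost is at most $4(ad_1^2+bd_2^2)$. Summing over the points proves the claim.
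\end{proof}

\section{Conic Relaxations of $K$-means Clustering}\label{sec:conic}

The exact program of \cite{PH} has one diagonal block for each cluster. Such a block is a symmetric matrix $\bm Q$ indexed by the coordinates $(\bm u,t,\bm s,w)\in\RR^N\times\RR\times\RR^N\times\RR$. Let $\bm f_n$ be the coefficient vector of the linear form $u_n+s_n-w$. For a cone $\mathcal K$ of such matrices, put
\[
\mathcal V(\mathcal K)=\big\{\bm Q_{uu}:\ \bm Q\in\mathcal K,\ \ Q_{tt}=\tr(\bm Q_{uu})=1,\ \ \diag(\bm Q_{uu})=\bm Q_{uw},\ \ \bm f_n^\top\bm Q\bm f_n=0\ \ \forall n\in[N]\big\}.
\]
Discarding the off-diagonal blocks and assigning $\bm x_1$ to the first cluster gives the problem
\begin{equation}\label{eq:block}
\begin{array}{cl}
\min&\displaystyle\frac12\sum_{i\in[K]}\tr(\bm D\bm V_i)\\
\st&\displaystyle\bm V_i\in\mathcal V(\mathcal K)\quad\forall i\in[K],\qquad
\sum_{i\in[K]}\bm V_i\mathbf e=\mathbf e,\qquad\mathbf e_1^\top\bm V_1\mathbf e=1 .
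\end{array}
\end{equation}
Let $\mathcal C$ be the generalized completely positive cone that consists of the finite sums of matrices $\bm q\bm q^\top$ with $\bm q=(\bm u,t,\bm s,w)\ge\bm 0$ and $\|\bm u\|\le t$. We define $L^\star$ as the value of \eqref{eq:block} for $\mathcal K=\mathcal C$.

For the larger cone of doubly non-negative matrices, \eqref{eq:block} is the relaxation $\mathcal R_0$ of \cite{PH}, with value $R_0^\star$. (In \cite{PH} the matrix $\bm Q$ is also bordered by a copy of its $t$-column, and the constraints on this copy are implied by those above.) The Peng--Wei bound is
\[
R_2^\star=\min\big\{\tfrac12\tr(\bm D\bm Y):\ \bm Y\text{ doubly non-negative},\ \bm Y\mathbf e=\mathbf e,\ \tr(\bm Y)=K\big\}.
\]

\begin{prop}\label{prop:partition}
With $\mathcal P$ ranging over the nonempty subsets of $[N]$, we have
\begin{equation}\label{eq:partition}
L^\star=\min\Big\{\sum_{\mathcal P}y_{\mathcal P}\var(\mathcal P):\ \bm y\ge\bm 0,\ \ \sum_{\mathcal P}y_{\mathcal P}\bm 1_{\mathcal P}=\mathbf e,\ \ \sum_{\mathcal P}y_{\mathcal P}=K\Big\}.
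\end{equation}
\end{prop}

\begin{proof}
Suppose that $\bm Q\in\mathcal C$ satisfies the constraints defining $\mathcal V(\mathcal C)$, and write it as a sum of terms $\bm q\bm q^\top$. The constraints $\bm f_n^\top\bm Q\bm f_n=0$ give $\bm u+\bm s=w\mathbf e$ in each term. Each term thus satisfies $u_n^2\le wu_n$ and $\|\bm u\|^2\le t^2$. The other constraints force equality in all of these. Hence either $\bm u=\bm 0$ and $t=0$, or $\bm u\bm u^\top=t^2\bm V_{\mathcal P}$ for some $\mathcal P$. The numbers $t^2$ sum to one. Conversely, $\bm V_{\mathcal P}$ arises from $t=1$, $w=|\mathcal P|^{-1/2}$, $\bm u=w\bm 1_{\mathcal P}$ and $\bm s=w\mathbf e-\bm u$. So $\mathcal V(\mathcal C)$ is the convex hull of the matrices $\bm V_{\mathcal P}$.

Adding the convex weights of $\bm V_1,\dots,\bm V_K$ turns a solution of \eqref{eq:block} into a solution of \eqref{eq:partition}. Conversely, given $\bm y$, set $\bm V_1=\sum_{\mathcal P\ni1}y_{\mathcal P}\bm V_{\mathcal P}$ and $\bm V_i=\frac1{K-1}\sum_{\mathcal P\not\ni1}y_{\mathcal P}\bm V_{\mathcal P}$ for $i\ge2$. Both maps preserve the objective value.
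\end{proof}

By the sampling argument of Inaba, Katoh and Imai~\cite{IKI}, a linear program of polynomial size approximates $L^\star$. Let $\mathcal F_\eps$ consist of all averages of $\lceil1/\eps\rceil$ data points, with repetition allowed.

\begin{lem}\label{lem:candidates}
We have $L^\star\le L(\mathcal F)$ for every finite $\mathcal F$, and $L(\mathcal F_\eps)\le(1+\eps)L^\star$.
\end{lem}

\begin{proof}
The pieces of an optimal state for $L(\mathcal F)$ form a fractional partition of total weight at most $K$. Moving their centers to the centroids does not increase the cost. Mixing with the partition into singletons, which has weight $N$ and cost zero, makes the total weight exactly $K$. This proves the first claim.

The average of $r$ independent uniform points of $\mathcal P$ serves $\mathcal P$ at the expected cost $(1+1/r)\var(\mathcal P)$. So every set in an optimal solution of \eqref{eq:partition} has a center in $\mathcal F_\eps$ of cost at most $(1+\eps)\var(\mathcal P)$.
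\end{proof}

We can now bound the loss at each step from the exact program to the Peng--Wei relaxation.

\begin{thm}\label{thm:chain}
Every instance satisfies $Z^\star\ge L^\star\ge R_0^\star\ge R_1^\star\ge R_2^\star$ and
\[
Z^\star\le11L^\star,\qquad L^\star\le2R_0^\star,\qquad L^\star\le5R_2^\star .
\]
\end{thm}

\begin{proof}
Partitions into $K$ clusters are feasible in \eqref{eq:partition}, and the matrices in $\mathcal C$ are doubly non-negative. Together with \eqref{eq:PH}, this gives the first chain. Corollary~\ref{cor:gap} and Lemma~\ref{lem:candidates} give $Z^\star\le11L^\star$ as $\eps\downarrow0$. Let $\mathcal X=(\bm x_n)_{n\in[N]}$ be the family of data points. Since $L^\star\le L(\mathcal X)$, it remains to bound $L(\mathcal X)$.

In a doubly non-negative block, $\bm f_q^\top\bm Q\bm f_q=0$ implies $\bm Q\bm f_q=\bm 0$. The $u_p$-coordinate of this equation gives $Q_{u_pu_q}\le Q_{u_pw}=Q_{u_pu_p}$. So for an optimal solution of $\mathcal R_0$, the matrix $\bm Y=\sum_i\bm V_i$ satisfies $Y_{pq}\le Y_{pp}$. It is therefore a fractional assignment to $\mathcal X$ of size $\tr(\bm Y)=K$ and cost $\tr(\bm D\bm Y)$. Hence $L(\mathcal X)\le2R_0^\star$.

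For the last bound, linear programming duality gives
\[
L(\mathcal X)=\max\Big\{\sum_q\theta_q-\lambda K:\ \sum_qG_{pq}\le\lambda\ \ \forall p\in[N]\Big\},
\qquad G_{pq}=(\theta_q-D_{pq})_+ .
\]
Fix an optimal $\lambda$, and take an optimal $\bm\theta$ of least Euclidean norm. Optimality implies $\bm\theta\ge\bm 0$. We claim that
\begin{equation}\label{eq:lip}
\big|\sqrt{\theta_p}-\sqrt{\theta_q}\big|\le\|\bm x_p-\bm x_q\|\qquad\forall p,q\in[N].
\end{equation}
Otherwise, after exchanging $p$ and $q$ if necessary, $\sqrt{\theta_p-\delta}>\sqrt{\theta_q+\delta}+\|\bm x_p-\bm x_q\|$ for some $\delta>0$. Move the amount $\delta$ from $\theta_p$ to $\theta_q$. If the new term of $q$ in some constraint is positive, then by the triangle inequality the term of $p$ in that constraint has dropped by the full amount $\delta$. So the new vector is feasible and optimal, and it has smaller norm. This contradiction proves \eqref{eq:lip}.

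Next we show that
\begin{equation}\label{eq:geo}
\tfrac12(\theta_p+\theta_q)\le\tfrac52D_{pq}+\sqrt{G_{pq}G_{qp}} .
\end{equation}
If $D_{pq}=0$, then $\theta_p=\theta_q$ and equality holds. Otherwise scale so that $D_{pq}=1$, and let $\theta_q=s^2\le\theta_p\le(s+1)^2$ with $s\geq0$. For $s\le1$ the left side is at most $\frac52$. For $s>1$, inequality \eqref{eq:geo} reads $(\sqrt{\theta_p-1}-\sqrt{\theta_q-1})^2\le3$. This holds because $\sqrt{s^2+2s}\le\sqrt{s^2-1}+\sqrt3$.

Finally, let $\bm Y$ be optimal for $R_2^\star$. Then $0\le Y_{pq}\le\sqrt{Y_{pp}Y_{qq}}$, so \eqref{eq:geo} yields
\[
\sum_q\theta_q=\sum_{p,q}Y_{pq}\frac{\theta_p+\theta_q}2
\le5R_2^\star+\sum_{p,q}\frac{Y_{pp}G_{pq}+Y_{qq}G_{qp}}2\le5R_2^\star+\lambda K .
\]
Thus $L(\mathcal X)\le5R_2^\star$.
\end{proof}

\section{Approximation Algorithm for $K$-means Clustering}\label{sec:algo}

Corollary~\ref{cor:gap} loses a factor $4$ to meet the limit on the number of centers. To avoid this loss, we replace the fixed price $\lambda$ in Theorem~\ref{thm:lmp} by a price that grows slowly with the size. Fix a rational $\eps\in(0,1]$ and put
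\[
\mathcal F=\mathcal F_\eps,\qquad L=L(\mathcal F),\qquad\alpha=\tfrac{11}4+\eps,\qquad M=\lceil3456/\eps^2\rceil .
\]
We assume $L>0$, since otherwise Lemma~\ref{lem:coarse} directly gives at most $K$ centers of cost zero. Let $\psi$ be the increasing convex function that interpolates linearly between the values
\[
\psi(i)=\eps L\,(1+M^{-2})^{i-K},\qquad i\in\mathbb Z .
\]
For $\mathcal O\subseteq\mathcal F$, let $\Theta(\mathcal O)$ be the minimum of $\Phi_\alpha+\psi(k)$ over all states $(\mathcal O,\bm\pi)$. Since $0\le k\le2|\mathcal F|$, this is a linear program of polynomial size. Algorithm~\ref{alg:kmeans} opens centers greedily with respect to $\Theta$. The moves of Section~\ref{sec:moves} appear only in its analysis.

\begin{algorithm}[h!]
\caption{Rounding Algorithm for $K$-means Clustering}\label{alg:kmeans}
\begin{algorithmic}
\STATE \textbf{Input:} Data points $\bm x_1,\dots,\bm x_N$, number of clusters $K$, accuracy $\eps$.
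\STATE \textbf{Initialization:} Form $\mathcal F$, compute $L$, and set $\mathcal O=\emptyset$.
\WHILE{some $\bm c\in\mathcal F$ satisfies $\Theta(\mathcal O\cup\{\bm c\})<\Theta(\mathcal O)$}
\STATE Add $\bm c$ to $\mathcal O$.
\ENDWHILE
\STATE Compute a state $(\mathcal O,\bm\pi)$ that attains $\Theta(\mathcal O)$.
\STATE \textbf{Output:} The cheapest outcome of Lemma~\ref{lem:coarse} for this state.
\end{algorithmic}
\end{algorithm}

\begin{prop}\label{prop:pseudo}
Algorithm~\ref{alg:kmeans} runs in polynomial time. It returns at most $K+c_\eps$ centers, where $c_\eps=1+\lceil2M^2\ln(5/\eps)\rceil$, and their cost is at most $(1+\eps)^2(\frac{11}4+2\eps)L^\star$.
\end{prop}

\begin{proof}
The loop runs at most $|\mathcal F|$ times. The final state satisfies
\begin{equation}\label{eq:final}
\Phi_\alpha+\psi(k)\le\Theta(\emptyset)\le\alpha L+\psi(K)=\big(\tfrac{11}4+2\eps\big)L\le5L .
\end{equation}
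Hence $(1+M^{-2})^{\lfloor k\rfloor-K}\le5/\eps$, which gives $\lceil k\rceil\le K+c_\eps$.

We now show that $A$ is small in the final state. Apply Theorem~\ref{thm:moves} to this state. By the stopping rule, no state with open set $\mathcal O^t$ has a smaller value of $\Phi_\alpha+\psi(k)$. Let $\lambda_-$ and $\lambda_+$ be the least and greatest slopes of $\psi$ on $[k-M,k+1]$. Then
\begin{equation}\label{eq:slopes}
\lambda_+\le(1+M^{-2})^{M+1}\lambda_-\le\big(1+\tfrac3M\big)\big(1-\tfrac1M\big)\lambda_- .
\end{equation}
Every move has $\Delta_tk\le1$. We distinguish three cases.
\begin{itemize}
\item If $\Delta_tk\ge0$, then $\Delta_t\Phi_\alpha\ge-\lambda_+\Delta_tk$.
\item If $-M\le\Delta_tk<0$, then $\Delta_t\Phi_\alpha\ge\lambda_-|\Delta_tk|$.
\item If $\Delta_tk<-M$, put $s=M/|\Delta_tk|$ and consider the state $(\mathcal O^t,(1-s)\bm\pi+s\bm\pi^t)$. For a fixed open set, the potential is affine in $\bm\pi$ and the size is convex in $\bm\pi$. So this state changes the potential by at most $s\Delta_t\Phi_\alpha$ and the size by at most $1-M$. Hence $s\Delta_t\Phi_\alpha\ge\lambda_-(M-1)$, that is, $\Delta_t\Phi_\alpha\ge(1-\frac1M)\lambda_-|\Delta_tk|$.
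\end{itemize}
Let $U=\sum\rho_t|\Delta_tk|$ and $W=\sum\rho_t\Delta_t\Phi_\alpha$, where both sums run over the moves with $\Delta_tk<0$. Then $W\ge(1-\frac1M)\lambda_-U$. The three inequalities in \eqref{eq:moves}, together with \eqref{eq:slopes}, give
\[
-\eps A\ge\sum_t\rho_t\Delta_t\Phi_\alpha\ge W-\lambda_+U\ge-\frac{3W}M\ge-\frac{6\Phi_\alpha}M .
\]
Thus $576A\le\eps\Phi_\alpha$. By Lemma~\ref{lem:coarse}, the output costs at most $(1+\eps)\Phi_\alpha$. The claim now follows from \eqref{eq:final} and Lemma~\ref{lem:candidates}.
\end{proof}

It remains to remove the $c_\eps$ extra centers. As in \cite{CGLSS,Anand}, we treat separately the instances whose optimal value is sensitive to the number of centers. Since our surplus is a constant, the following result of Awasthi, Blum and Sheffet suffices. We write $Z_\ell^\star$ for the value of \eqref{eq:kmeans} with $\ell$ centers.

\begin{prop}[\cite{ABS}]\label{prop:ABS}
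For fixed $\gamma,\eps>0$ there is a randomized algorithm, with running time polynomial in $\ell$ and the size of the data, that has the following property. If $Z_{\ell-1}^\star>(1+\gamma)Z_\ell^\star$, then with probability at least $\frac12$ it returns $\ell$ centers of cost at most $(1+\eps)Z_\ell^\star$.
\end{prop}

\begin{thm}\label{thm:main}
For every fixed $\eps>0$ there is a randomized polynomial-time algorithm that, on every instance of \eqref{eq:kmeans}, returns at most $K$ centers whose cost is at most $(\frac{11}4+\eps)Z^\star$ with probability at least $\frac12$.
\end{thm}

\begin{proof}
Write $c=c_\eps$. If $K\le c$, we try all sets of at most $K$ centers from $\mathcal F_\eps$. By the proof of Lemma~\ref{lem:candidates}, one of them costs at most $(1+\eps)Z^\star$.

If $K>c$, we run Algorithm~\ref{alg:kmeans} with $K-c$ in place of $K$. For every $\ell$ with $K-c<\ell\le K$, we also run the algorithm of Proposition~\ref{prop:ABS} with $\gamma=\eps/c$, stopping it at its time bound. We return the cheapest output that has at most $K$ centers.

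Suppose that $Z_{\ell-1}^\star\le(1+\gamma)Z_\ell^\star$ for all these $\ell$. Then $Z_{K-c}^\star\le e^\eps Z^\star$, and Proposition~\ref{prop:pseudo} gives a cost of at most $e^\eps(1+\eps)^2(\frac{11}4+2\eps)Z^\star$. Otherwise let $\ell$ be the largest index for which the inequality fails. Then $Z_\ell^\star\le e^\eps Z^\star$, and Proposition~\ref{prop:ABS} gives a cost of at most $e^\eps(1+\eps)Z^\star$ with probability at least $\frac12$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{rem}
We do not show that $11/4$ is optimal, and we were unable to reach the ratio $2$. Relative to $L^\star$, the factor $11/4+\eps$ is proved only with $c_\eps$ extra centers. With exactly $K$ centers, our bounds on the gaps are those of Theorem~\ref{thm:chain}, and we do not expect them to be sharp. The algorithm is of theoretical interest only, since already $\mathcal F_\eps$ can have $N^{\Theta(1/\eps)}$ elements.
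\end{rem}

\begin{thebibliography}{99}
\bibitem{ANSW} S.~Ahmadian, A.~Norouzi-Fard, O.~Svensson, and J.~Ward. Better guarantees for $k$-means and Euclidean $k$-median by primal-dual algorithms. \emph{SIAM J. Comput.}, 49(4), 2020.
\bibitem{ANS} H.-C.~An, A.~Norouzi-Fard, and O.~Svensson. Dynamic facility location via exponential clocks. \emph{ACM Trans. Algorithms}, 13(2), 2017.
\bibitem{Anand} A.~Anand, M.~Charikar, V.~Cohen-Addad, R.~Gao, F.~Grandoni, E.~Lee, A.~Sharma, and E.~van Wijland. Spectral dual fitting for $k$-means. arXiv:2607.14654, 2026.
\bibitem{Relax} P.~Awasthi, A.~S.~Bandeira, M.~Charikar, R.~Krishnaswamy, S.~Villar, and R.~Ward. Relax, no need to round: Integrality of clustering formulations. In \emph{ITCS}, 2015.
\bibitem{ABS} P.~Awasthi, A.~Blum, and O.~Sheffet. Stability yields a PTAS for $k$-median and $k$-means clustering. In \emph{FOCS}, 2010.
\bibitem{ACKS} P.~Awasthi, M.~Charikar, R.~Krishnaswamy, and A.~K.~Sinop. The hardness of approximation of Euclidean $k$-means. In \emph{SoCG}, 2015.
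\bibitem{Ball} K.~Ball. Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom. Funct. Anal.}, 2(2), 1992.
\bibitem{Byrka} J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.
\bibitem{CCGGLW} M.~Charikar, V.~Cohen-Addad, R.~Gao, F.~Grandoni, E.~Lee, and E.~van Wijland. A $(4+\epsilon)$-approximation for Euclidean $k$-means via non-monotone dual-fitting. In \emph{STOC}, 2026.
\bibitem{CL} M.~Charikar and S.~Li. A dependent LP-rounding approach for the $k$-median problem. In \emph{ICALP}, 2012.
\bibitem{CEMN} V.~Cohen-Addad, H.~Esfandiari, V.~Mirrokni, and S.~Narayanan. Improved approximations for Euclidean $k$-means and $k$-median, via nested quasi-independent sets. In \emph{STOC}, 2022.
\bibitem{CGLSS} V.~Cohen-Addad, F.~Grandoni, E.~Lee, C.~Schwiegelshohn, and O.~Svensson. A $(2+\varepsilon)$-approximation algorithm for metric $k$-median. In \emph{STOC}, 2025.
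\bibitem{duMerle} O.~du Merle, P.~Hansen, B.~Jaumard, and N.~Mladenovi\'c. An interior point algorithm for minimum sum-of-squares clustering. \emph{SIAM J. Sci. Comput.}, 21(4), 2000.
\bibitem{IKI} M.~Inaba, N.~Katoh, and H.~Imai. Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering. In \emph{SoCG}, 1994.
\bibitem{JV} K.~Jain and V.~V.~Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. \emph{J. ACM}, 48(2), 2001.
\bibitem{Kanungo} T.~Kanungo, D.~M.~Mount, N.~S.~Netanyahu, C.~D.~Piatko, R.~Silverman, and A.~Y.~Wu. A local search approximation algorithm for $k$-means clustering. \emph{Comput. Geom.}, 28, 2004.
\bibitem{KLS} R.~Krishnaswamy, S.~Li, and S.~Sandeep. Constant approximation for $k$-median and $k$-means with outliers via iterative rounding. In \emph{STOC}, 2018.
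\bibitem{MVW} D.~G.~Mixon, S.~Villar, and R.~Ward. Clustering subgaussian mixtures by semidefinite programming. \emph{Inf. Inference}, 6(4), 2017.
\bibitem{PW} J.~Peng and Y.~Wei. Approximating $K$-means-type clustering via semidefinite programming. \emph{SIAM J. Optim.}, 18(1), 2007.
\bibitem{PH} M.~N.~Prasad and G.~A.~Hanasusanto. Improved conic reformulations for $K$-means clustering. \emph{SIAM J. Optim.}, 28(4), 2018. Theorem numbers refer to arXiv:1706.07105.
\end{thebibliography}
\end{document}
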